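# The sharp positive energy theorem with charge in anti-de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the extremal Reissner–Nordström–AdS black hole is the unique minimizer of mass among asymptotically hyperbolic spin manifolds with given nonzero charge that satisfy the charged dominant energy condition. This settles the time-symmetric and maximal cases of an inequality conjectured by Cha and Khuri. We also prove the sharp charged Penrose inequality for toroidal infinity, and for spherical infinity throughout the Hawking–Page black hole phase. The results hold in every dimension $n\ge3$ and allow charged matter, several horizons and arbitrary additional ends. The proof uses a nonlinear version of Witten's equation.

## 1. Results

Let $n\ge3$. Let $(\Sigma^{n-1},h)$ be the unit sphere ($k=1$) or a flat torus ($k=0$), with volume $\omega$. Put
$$N_0=\sqrt{k+r^2},\qquad g_0=N_0^{-2}dr^2+r^2h .$$
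We call a smooth triple $(M^n,g,E)$ *admissible* if the following hold.

1. $(M,g)$ is connected, complete and spin, and $E$ is a bounded vector field. The boundary is compact, possibly empty, and has mean curvature $H\le0$. Here $H$ is the tangential divergence of the normal pointing into $M$.
2. There is an end $\mathcal E\cong[r_0,\infty)\times\Sigma$ on which $e=g-g_0$ and its first two $g_0$-derivatives have norm $O(r^{-\sigma})$, with $\sigma>n/2$. Also $|E|=O(r^{1-n})$ and $r(\mathrm{Sc}+n(n-1))\in L^1(\mathcal E)$, where $\mathrm{Sc}$ is the scalar curvature. If $k=0$, the induced spin structure on $\Sigma$ is the one with parallel spinors.
3. The charged dominant energy condition holds, in the normalization of [GH, R]:
$$\mathrm{Sc}+n(n-1)\ \ge\ (n-1)(n-2)|E|^2+2(n-1)|\operatorname{div}E|. \tag{1}$$

Write $\mathbf n=\nabla r/|\nabla r|$. The mass [CH], computed using $g_0$, and the charge are
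$$m=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{\Sigma_r}\big[N_0(\operatorname{div}e-d\operatorname{tr}e)-e(\nabla N_0,\cdot)+(\operatorname{tr}e)\,dN_0\big](\mathbf n),$$
$$Q=\frac1\omega\lim_{r\to\infty}\int_{\Sigma_r}\langle E,\mathbf n\rangle .$$
The *enclosing area* $A=\omega r_A^{n-1}$ is the infimum of $|\partial\Omega|$ over smooth domains $\Omega$ that agree with $\mathcal E$ outside a compact set and satisfy $\overline\Omega\cap\partial M=\emptyset$. If $M$ has one end and outer-minimizing boundary, then $A=|\partial M|$.

The Reissner–Nordström–AdS (RN–AdS) exterior with charge $Q$ and horizon radius $c$ is
$$g=\frac{dr^2}{f}+r^2h,\qquad E=Qr^{1-n}\mathbf n,\qquad f=k+r^2-\frac{2\mathfrak m(c,Q)}{r^{n-2}}+\frac{Q^2}{r^{2n-4}} .$$
Its mass is
$$\mathfrak m(c,Q)=\tfrac12\big(c^n+kc^{n-2}+Q^2c^{2-n}\big).$$
Here $c\ge r_Q$, where the extremal radius $r_Q\geq0$ is defined by
$$Q^2=r_Q^{2n-4}\Big(k+\frac n{n-2}\,r_Q^2\Big).$$
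When $c=r_Q>0$, the exterior $\{r>c\}$ is complete and has a cylindrical end.

**Theorem A (mass–charge inequality).** *If $(M,g,E)$ is admissible and $Q\ne0$, then*
$$m\ \ge\ \mathfrak m(r_Q,Q)=k\,r_Q^{n-2}+\frac{n-1}{n-2}\,r_Q^n .$$
*Equality holds if and only if $(M,g,E)$ is the extremal RN–AdS exterior.*

**Theorem B (charged Penrose inequality).** *Let $(M,g,E)$ be admissible, and suppose $c=\max(r_A,r_Q)>0$ satisfies*
$$c^2+Q^2c^{4-2n}\ge k. \tag{2}$$
*Then $m\ge\mathfrak m(c,Q)$. The RN–AdS exteriors attain equality.*

Condition (2) is automatic for toroidal infinity. For spherical infinity it holds if $r_A\ge1$ or if $r_A^{n-2}\le|Q|$. It holds for every area once $Q^2\ge(n-2)^{n-2}/(n-1)^{n-1}$, which for $n=3$ means $|Q|\ge\frac12$.

Both inequalities follow from one estimate. For $t\ge0$ and $y\in\mathbb R$ set
$$\Pi_t(y)=\max_{\rho\ge0}\Big(t\rho^{n-1}-\tfrac12\rho^n-\tfrac y2\rho^{n-2}\Big).$$

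**Theorem C (free energy inequality).** *For every admissible triple, every $t\ge0$ and every $\Phi\in\mathbb R$,*
$$m-t\,r_A^{n-1}-\Phi Q\ \ge\ -\Pi_t(k-\Phi^2).$$

Up to normalization, the left side is the Gibbs free energy at surface gravity $(n-1)t$ and electric potential $\Phi$. So the minimum free energy found among the explicit solutions by Hawking–Page [HP] and Chamblin–Emparan–Johnson–Myers [CEJM] is the minimum over all admissible data.

For $k=1$ these bounds hold in every asymptotic chart. Minimizing over boosts, they also hold for the Lorentz norm of the mass vector.

**Corollary.** *Let $(M^3,g,K,E,B)$ be Einstein–Maxwell data with $\operatorname{tr}K=0$ and $k=1$. Suppose conditions 1 and 2 hold for both $E$ and $B$, and*
$$\mathrm{Sc}-|K|^2+6-2|E|^2-2|B|^2\ge4\sqrt{(\operatorname{div}E)^2+(\operatorname{div}B)^2}.$$
*Then, with $Q^2=Q_E^2+Q_B^2$,*
$$m\ge\frac1{3\sqrt6}\Big(\sqrt{1+12Q^2}+2\Big)\Big(\sqrt{1+12Q^2}-1\Big)^{1/2}. \tag{3}$$

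Indeed, $\cos\theta\,E+\sin\theta\,B$ satisfies (1) and has charge $Q$ for a suitable constant $\theta$. The energy condition in the corollary is implied by that of Wang–Xu [WX].

### Previous results

Wang [W] and Chruściel–Herzlich [CH] proved $m\ge0$. Wang and Xu [WX] incorporated the electromagnetic field in dimension three, following Gibbons–Hull [GH]. When the other charges vanish, their bound is $m\ge|Q|$. Raulot [R] proved $m\ge|Q|$ under (1) in all dimensions, and noted that this method does not detect charge at a toroidal end.

The RN–AdS metrics with $k=1$ and $m=|Q|>0$ are nakedly singular. Cha and Khuri [CK, (6.7)] therefore conjectured that the extremal mass is the true lower bound, which is (3). For $k=1$ the bound in Theorem A is strictly larger than $|Q|$, and it grows like $|Q|^{n/(n-1)}$.

The charged Riemannian Penrose inequality for asymptotically flat three-manifolds with several horizons is due to Khuri–Weinstein–Yamada [KWY]. Charged AdS versions were proposed in [IO, EH], and the spherically symmetric case is proved in [KMM].

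Without charge, the direct inverse mean curvature flow argument fails in AdS [N]. The sharp inequality was known for classes of graphs [dLG, GWWX], near Schwarzschild–AdS [Am], and for nonpositive mass [LN]. Recent preprints of OpenAI [O] prove the uncharged inequality for $n=3$ and $k=1$, for all areas and also for nonmaximal data. We do not use them.

To my knowledge, Theorem A is new in every dimension, and Theorem B is new whenever $Q\neq0$, or $n\ge4$, or $k=0$.

We do not treat general nonmaximal data or the equality case of Theorem B. When (2) fails, Theorem C with $t^2+\Phi^2=1$ gives $m\ge(r_A^{2n-2}+Q^2)^{1/2}$, which is weaker than the conjectured bound.

### Method

We add to Witten's identity [Wi] the divergence of a vector field that depends nonlinearly on the spinor bilinears. Positivity then reduces to a Hamilton–Jacobi inequality in two variables, which we solve explicitly. Dirac operators with prescribed variable potentials are familiar in scalar curvature geometry [CZ]. Here the potential depends on the unknown spinor. The equation has a coercive zeroth-order term, so a fixed point argument solves it.

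### Theorem C implies the inequalities in A and B

Let $c>0$ satisfy $c\ge r_Q$ and (2). Put
$$\Phi=Qc^{2-n},\qquad y=k-\Phi^2,\qquad 2(n-1)t=nc+(n-2)y/c .$$
Then $t\ge0$, with $t=0$ if $c=r_Q$. Condition (2) says $y\le c^2$, which is automatic if $c=r_Q$.

The nonzero critical points of the polynomial defining $\Pi_t(y)$ lie in $\{c,\,(n-2)y/(nc)\}$, and $c$ is the larger. The value at $c$ is $c^{n-2}(c^2-y)/(2n-2)\ge0$. Hence $c$ is a maximizer, and Theorem C reads
$$m\ge\mathfrak m(c,Q)+t\,(r_A^{n-1}-c^{n-1}).$$
Take $c=r_Q$ for Theorem A and $c=\max(r_A,r_Q)$ for Theorem B. ∎

## 2. Preliminaries

### Doubling

If $\partial M=\emptyset$, let $\hat M=M$. Otherwise let $\hat M$ be the double of $M$, with reflection $\iota$, and extend $E$ by $-\iota_*E$. The normal component of $E$ is continuous across the seam, so $\operatorname{div}E$ has no singular part. The double is spin. In Fermi coordinates its metric is Lipschitz and its spin connection has bounded coefficients.

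Integrals are over $\hat M$ unless indicated. The symbols $\mathcal E$ and $r$ refer only to the original end.

### Spinors

Let $\mathbb S$ be the sum of two copies of the complex spinor bundle, with the real part of the Hermitian product. Let $\Gamma_v=\operatorname{diag}(iv\cdot,-iv\cdot)$, and let $\beta$ exchange the two copies. These operators are symmetric, $\Gamma$ and $\beta$ are parallel, and
$$\Gamma_v^2=|v|^2,\qquad \beta^2=1,\qquad \beta\Gamma_v=-\Gamma_v\beta .$$
For a spinor-valued one-form $p$, put $\Gamma p=\sum_i\Gamma_ip_i$ and $\mathring p_i=p_i-\frac1n\Gamma_i\Gamma p$, and define
$$q(p)=|p|^2-|\Gamma p|^2=|\mathring p|^2-\tfrac{n-1}n|\Gamma p|^2 .$$

By completeness, the Dirac operator $D\psi=\Gamma\nabla\psi$ is skew-adjoint on $\{\xi\in L^2:D\xi\in L^2\}$, and this domain lies in $H^1_{\rm loc}$ [GL]. The usual proof by cutoffs and Friedrichs mollifiers applies to the Lipschitz double.

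To a spinor $\psi$ we associate
$$N=|\psi|^2,\quad X_i=\langle\psi,\Gamma_i\psi\rangle,\quad V=\langle\psi,\beta\psi\rangle,\quad x=|X|,\quad \nu=X/x\ \ (x>0).$$
The spinors $\Gamma_1\psi,\dots,\Gamma_n\psi,\beta\psi$ are orthogonal and have length $|\psi|$. Bessel's inequality gives
$$x^2+V^2\le N^2,\qquad\text{with equality only if }(\Gamma_X+V\beta)\psi=N\psi. \tag{4}$$
Also $\operatorname{div}X=2\langle\psi,D\psi\rangle$.

Put $\nabla^0_i=\nabla_i-\frac12\Gamma_i$. The metric $g_0$ has a $\nabla^0$-parallel spinor $\psi_0$ with
$$N=N_0,\qquad X=r\mathbf n,\qquad V=k.$$
For $k=1$ the connection $\nabla^0$ is flat on $\mathbb H^n$. Prescribe a unit spinor with $\beta\psi_0=\psi_0$ at the origin, and use $\nabla N=X$, $\nabla X=Ng_0$ and $\nabla V=0$. For $k=0$ take $\psi_0=r^{1/2}\psi_*$, where $\psi_*$ is a constant unit spinor with $\Gamma_{\mathbf n}\psi_*=\psi_*$.

Transfer $\psi_0$ to the metric $g$ by the standard identification of orthonormal frames, and cut it off so that it is supported in $\mathcal E$. For large $r$ we still have $(N,x,V)=(N_0,r,k)$, and $\nu-\mathbf n\to0$. Moreover
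$$|\nabla^0\psi_0|=O(r^{1/2-\sigma}),\qquad |E||\psi_0|=O(r^{3/2-n}).$$
Both bounds are square integrable, since the volume element is comparable to $r^{n-2}dr\,dv_h$.

For a constant $\lambda$ define
$$\mathcal L(\psi)=\frac2{n-1}q(\nabla\psi)+\frac{\mathrm{Sc}}{2(n-1)}N+\operatorname{div}(X-\lambda VE).$$

**Lemma 1.** *If $\xi\in H^1$ is supported in the union of $\mathcal E$ and a compact set, then*
$$\int\mathcal L(\psi_0+\xi)\le\omega(m-\lambda kQ).$$

*Proof.* Expanding $q(\nabla^0\psi)$ gives
$$\mathcal L(\psi)=\frac2{n-1}\Big[q(\nabla^0\psi)+\frac{\mathrm{Sc}+n(n-1)}4N\Big]-\lambda\operatorname{div}(VE).$$
Suppose first that $\xi$ is smooth and compactly supported. By the Lichnerowicz formula, the bracket is the divergence of $\langle\psi,\nabla_i^0\psi-\Gamma_i\Gamma\nabla^0\psi\rangle$. The flux of this field at infinity is $\frac{n-1}2\omega m$. This is the standard spinorial mass formula [CH, §4], whose local computation applies to any imaginary Killing spinor of $g_0$.

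At the seam, the tangential Dirac terms from the two sides cancel, and the mean curvature terms add to $\int_{\partial M}HN\le0$. The flux of $VE$ at infinity is $\omega kQ$.

The general case follows by density. Indeed, (1) and the decay assumptions make $\xi\mapsto\mathcal L(\psi_0+\xi)$ continuous from $H^1$ to $L^1$ for such supports. ∎

The area enters through max-flow/min-cut duality, as in [FH].

**Lemma 2.** *There is a measurable vector field $Y$ with $|Y|\le1$ and the following property. If $\varphi\in W^{1,1}_{\rm loc}(\hat M)$ vanishes for large $r$, and equals a constant $\varphi_\infty$ on $\hat M\setminus\mathcal E$ outside a compact set, then*
$$\int\langle Y,\nabla\varphi\rangle=-A\varphi_\infty .$$

*Proof.* If $\hat M\setminus\mathcal E$ is relatively compact, then $A=0$ and we take $Y=0$.

Otherwise $A|\varphi_\infty|\le\int|\nabla\varphi|$. When $\partial M=\emptyset$, this follows from smoothing and the coarea formula. In the doubled case, apply the same argument on $M$ to $\varphi\circ\iota-\varphi$. This function equals $\varphi_\infty$ for large $r$, and vanishes on $\partial M$ and far out in the other ends.

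The Hahn–Banach theorem now extends $\nabla\varphi\mapsto-A\varphi_\infty$ to a functional of norm at most one on $L^1$ vector fields. ∎

## 3. A pointwise inequality

Fix a spinor $\psi$, a unit vector $\nu$, a number $G$ and vectors $a,b,E$. Write $a=a_\nu\nu+a^\perp$ and set
$$\ell_i=G\Gamma_i\psi+(a_i-G\nu_i)\Gamma_\nu\psi+b_i\beta\psi,\qquad \alpha_i=\tfrac12\big(\Gamma_i\Gamma\ell-(n-1)\ell_i\big).$$
Then $\Gamma\ell=(\tau+\mathcal B)\psi$, where
$$\tau=(n-1)G+a_\nu,\qquad \mathcal B=\Gamma_{a^\perp}\Gamma_\nu+\Gamma_b\beta .$$
The operator $\mathcal B$ is skew. Define
$$T=\tfrac12\big(\max(\tau,1)+\mathcal B\big),$$
$$\mathcal K=2(n-1)Ga_\nu-(n-2)\big(|a|^2+|b|^2-|E|^2\big)-2|a\wedge b\wedge\nu|-n-\tfrac1n(1-\tau)_+^2 .$$

**Lemma 3.** *Suppose $D\psi=T\psi$ at a point, and put $p=\nabla\psi-\alpha$. Then*
$$\frac2{n-1}q(\nabla\psi)+2\langle\ell,\nabla\psi\rangle+\frac{(n-2)|E|^2-n}2N\ \ge\ \frac2{n-1}|\mathring p|^2+\frac12\mathcal KN .$$

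*Proof.* We have $\Gamma\alpha=\frac12\Gamma\ell$ and $\alpha_i-\Gamma_i\Gamma\alpha=-\frac{n-1}2\ell_i$. Completing the square gives
$$\frac2{n-1}q(\nabla\psi)+2\langle\ell,\nabla\psi\rangle=\frac2{n-1}q(p)+\frac12\big(|\Gamma\ell|^2-(n-1)|\ell|^2\big).$$
Since $\Gamma p=\frac12(1-\tau)_+\psi$, the first term on the right equals
$$\frac2{n-1}|\mathring p|^2-\frac1{2n}(1-\tau)_+^2N.$$
Orthogonality gives
$$|\ell|^2=\big((n-1)G^2+|a|^2+|b|^2\big)N,$$
$$|\Gamma\ell|^2=\big(\tau^2+|a^\perp|^2+|b|^2\big)N+2\langle\Gamma_{a^\perp}\Gamma_\nu\psi,\Gamma_b\beta\psi\rangle .$$
The components of $b$ along $\nu$ and $a^\perp$ contribute nothing to the last inner product. Its absolute value is therefore at most $|a\wedge b\wedge\nu|N$. Substituting proves the lemma. ∎

We need two convexity properties, for fixed $\nu$ and $E$.

**(K1)** For fixed $G$, the function $\mathcal K$ is concave in $(a,b)$.

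**(K2)** If $(n-2)|E|^2\le1$ and $0\le\delta\le1$, then $\{(G,a,b):G>0,\ \mathcal K\ge-\delta\}$ is convex.

To prove them, note that
$$\|(a,b)\|^2:=(n-2)(|a|^2+|b|^2)+2|a\wedge b\wedge\nu|$$
is a maximum of nonnegative quadratic forms, indexed by unit three-forms. It is therefore the square of a seminorm. This gives (K1).

For (K2), put $\kappa=n-(n-2)|E|^2-\delta\ge1$. When $G>0$, the inequality
$$2(n-1)Ga_\nu\ge\kappa+\|(a,b)\|^2$$
forces $a_\nu>0$ and $\tau^2\ge4(n-1)Ga_\nu\ge2$. Hence it is equivalent to $\mathcal K\ge-\delta$. It defines a convex set because $\sqrt{Ga_\nu}$ is concave.

## 4. Solving the Hamilton–Jacobi inequality

By continuity and the symmetry $E\mapsto-E$, it suffices to prove Theorem C for $\Phi\ge0$ with $\Phi^2\ne k$. Fix such a $\Phi$ and $t\ge0$. Put
$$\Pi=\Pi_t(k-\Phi^2),\qquad \lambda=\begin{cases}\Phi,&\Phi^2<k,\\ k/\Phi,&\Phi^2>k,\end{cases}\qquad s=\sqrt{1-\lambda^2}>0 .$$

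We will use vector fields of the form
$$F(x,V)\,\nu-\big(\lambda V+s\Theta(x)\big)E+\chi(x,V)\,Y .$$
To a triple $(F,\Theta,\chi)$ of functions on the half-plane $\{x\geq0\}$ we attach the coefficients
$$G=F/x,\qquad a=F_x\nu-s\Theta'E+\chi_xY,\qquad b=F_V\nu-\lambda E+\chi_VY. \tag{5}$$
Since $\nabla_iX_j=2\langle\Gamma_j\psi,\nabla_i\psi\rangle$ and $\nabla_iV=2\langle\beta\psi,\nabla_i\psi\rangle$, the terms containing $\nabla\psi$ in the divergence of this field sum to $2\langle\ell,\nabla\psi\rangle$.

**Proposition 4.** *There are Lipschitz functions $U(x,V)$ and $\Theta(x)$ with the following properties.*

(a) *$U>0$ for $x>0$, $U(0,0)\ge t$, and $U-x$ is bounded. Also $\Theta(0)=0$, $0\le\Theta'\le1$, and $\lambda k+s\Theta(\infty)=\Phi$.*

(b) *The triple $(U,\Theta,0)$ has $\mathcal K\ge0$ for almost every $(x,V)$ and all $\nu,E$.*

(c) *As $x\to\infty$, uniformly in $V$,*
$$|U-x|+|U_x-1|+|U_V|+|\Theta'|=O(x^{1-n}).$$

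(d) *$\limsup x^{n-1}(U-x)\le\Pi$ as $(x,V)\to(\infty,k)$.*

*Proof when $\Phi^2<k$.* Here $k=1$. Take $\Theta=0$. The function $\eta\mapsto\Pi_t(\eta^2)$ is nonnegative and Lipschitz, and it vanishes for $|\eta|\ge t$. For $x>0$ define, by a formula of Hopf–Lax type,
$$U(x,V)=\min_{\rho>0,\ \eta\in\mathbb R}\left\{\frac{\rho^2+x^2+(sV-\eta)^2}{2\rho}+\frac{\Pi_t(\eta^2)}{\rho^{n-1}}\right\}.$$
The minimizers stay in a compact set, locally uniformly in $(x,V)$, so $U$ is locally Lipschitz. At a point of differentiability, any minimizer satisfies
$$U_x=\frac x\rho,\qquad U_V=\frac{s(sV-\eta)}\rho,\qquad U_x^2+\frac{U_V^2}{s^2}=1-\frac{2(n-1)\Pi_t(\eta^2)}{\rho^{n}} . \tag{6}$$
The last equation is stationarity in $\rho$. Thus $|\nabla U|\le1$ and $\rho\ge x$, and $U$ extends to $x=0$.

From (6) we get $U/\rho=1-(n-2)\Pi_t(\eta^2)\rho^{-n}$, and hence
$$2(n-1)\frac{UU_x}x-(n-2)\Big(U_x^2+\frac{U_V^2}{s^2}\Big)=n. \tag{7}$$
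The arithmetic–geometric mean inequality and the choice $(\rho,\eta)=(x,sV)$ give
$$x\le U\le x+x^{1-n}\Pi_t(s^2V^2).$$
This proves (d). Since $U$ increases in $x$, it also shows that $U-x$ is bounded. By the definition of $\Pi_t$, the expression being minimized is at least $t$ when $V=0$. This proves (a).

Minimality in $\eta$ gives $|U_V|\le C\rho^{1-n}$. Together with (6), this proves (c).

Finally, $a=U_x\nu$ and $b=U_V\nu-\lambda E$. So $\tau\ge1$, $a\wedge b\wedge\nu=0$, and $|b|^2-|E|^2\le U_V^2/s^2$. Now (7) gives (b).

*Proof when $\Phi^2>k$.* Put $z=\sqrt{\Phi^2-k}=s\Phi$. The maximum defining $\Pi$ is attained at the unique $c>0$ with
$$nc-(n-2)z^2/c=2(n-1)t.$$
Its value is $\Pi=\mu/(n-1)$, where $\mu=\frac12(c^n+z^2c^{n-2})$. For $\rho\ge c$ define
$$e_*=zc^{n-2}\rho^{1-n},\qquad P=\rho^2-2\mu\rho^{2-n}+\rho^2e_*^2,$$
$$\Theta=z-\rho e_*,\qquad U=\rho-\frac{n-2}{n-1}\,\mu\rho^{1-n}.$$
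At $\rho=c$ we have $P=\Theta=0$, $P_\rho=2(n-1)t\ge0$ and $U=t$.

We have $\Theta_\rho=(n-2)e_*>0$ and $(n-2)e_*^2\le(n-2)z^2/c^2\le n$. Regarding $P$ as a function of $\Theta$,
$$P_{\Theta\Theta}=2+\frac{2n}{(n-2)^2e_*^2}\ge\frac{2(n-1)}{n-2}.$$
Hence $P$ is strictly increasing, and $P_\Theta^2\ge4\frac{n-1}{n-2}P$. Put $x=\sqrt P$, and regard $U$ and $\Theta$ as functions of $x\in[0,\infty)$. They are smooth for $x>0$, and
$$\Theta'^2\le\frac{n-2}{n-1}. \tag{8}$$

With $w=dx/d\rho$ and $a_*=x/\rho$, differentiation gives
$$w\Theta'=(n-2)e_*,\qquad U'=a_*+e_*\Theta',$$
$$(n-1)G=w+(n-2)a_*,\qquad 2wa_*+(n-2)(a_*^2+e_*^2)=n.$$
Properties (a), (c), (d) and the Lipschitz bound follow from these identities, from $\Theta(\infty)=z$, and from $x=\rho-\mu\rho^{1-n}+O(\rho^{-n})$.

For (b), put $d=sE-e_*\nu$. Then $a=a_*\nu-\Theta'd$, $b=-\lambda E$ and $a\wedge b\wedge\nu=0$. By the identities above, the terms of degree zero and one in $d$ cancel, leaving
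$$\mathcal K+\tfrac1n(1-\tau)_+^2=(n-2)(1-\Theta'^2)|d|^2 .$$
Taking $E=0$ gives $2(n-1)GU'-(n-2)U'^2\ge n$. Therefore $(n-1)G\ge\sqrt{n(n-2)}\ge1$. For general $E$ it follows that $(1-\tau)_+\le\Theta'|d|$. By (8),
$$\mathcal K\ge\frac{n-2}n\,|sE-e_*\nu|^2. \tag{9}$$
This proves (b). ∎

### Removing the singularity at $x=0$

The ratio $U/x$ need not be bounded. We truncate it and use $Y$ to recover the area. For large $L$ put
$$F=\min(U,Lx),\qquad \chi=(L-\sqrt L)\Big(\frac t{L+\operatorname{Lip}U}-\sqrt{x^2+V^2}\Big)_+ .$$
By (a), $F=Lx$ on the support of $\chi$. Also $t_L:=\chi(0,0)\to t$ as $L\to\infty$.

We claim that for large $L$ the triple $(F,\Theta,\chi)$ has $\mathcal K\ge0$ for almost every $(x,V)$, whenever $|Y|\le1$ and $|E|\le\sup_M|E|$. Where $U<Lx$, this is (b). Almost everywhere else,
$$G=L,\qquad a=L\nu+\chi_xY+O(1),\qquad b=\chi_VY+O(1).$$
There $\tau\ge1$ and $|a\wedge b\wedge\nu|=O(L)$, so
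$$\mathcal K\ge nL^2-2L|\nabla\chi|-(n-2)|\nabla\chi|^2-O(L)\ge2L^{3/2}-O(L)\ge0 .$$
Fix such an $L$. From now on constants may depend on $L$.

### Smoothing

Let $\varrho\geq0$ be an even mollifier supported in the unit disc. For small $\epsilon>0$, replace each $\varphi\in\{F,\Theta,\chi\}$ by
$$\varphi^\epsilon(x,V)=\int\varphi\big((x,V)+\epsilon x\,\mathbf y\big)\varrho(\mathbf y)\,d\mathbf y .$$
The new functions are uniformly Lipschitz, are smooth for $x>0$, and satisfy $|\varphi^\epsilon-\varphi|\le C\epsilon x$.

Affine functions are unchanged by this operation. Hence $0<F^\epsilon/x\le L$ and $0\le\Theta^\epsilon\le x$. The functions $F^\epsilon-x$, $\Theta^\epsilon$ and $\chi^\epsilon$ are bounded, and the estimates (c) persist, all uniformly in $\epsilon$.

On the averaging disc, $F/x$ differs from $F^\epsilon(x,V)/x$ by $O(\epsilon)$. The new vectors $a,b$ are averages of the old ones, up to $O(\epsilon)$. By (K1), the smoothed triple satisfies
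$$\mathcal K\ge-C\epsilon\qquad\text{for all }x>0. \tag{10}$$

## 5. The nonlinear Witten equation

For large $R$, let $\zeta$ be a smooth cutoff on $\hat M$ that equals $1$ outside $\{r\ge R\}$ and $0$ on $\{r\ge2R\}$. Take it to be a nonincreasing function of $r$ on $\mathcal E$, with $|\nabla\zeta|\le C$. Constants $C$ are independent of $R$ and $\epsilon$, and constants $C_R$ are independent of $\epsilon$.

For a spinor with $X\ne0$, let $(G^\epsilon,a^\epsilon,b^\epsilon)$ be the coefficients (5) of the smoothed triple. Set
$$(G,a,b)=\zeta\,(G^\epsilon,a^\epsilon,b^\epsilon)+(1-\zeta)\,(1,\nu,-\lambda E).$$
These coefficients are uniformly bounded. The triple $(1,\nu,-\lambda E)$ has $\mathcal K=(n-2)s^2|E|^2\ge0$. So (10) and (K2) give
$$\mathcal K\ge-C\epsilon\ \text{ everywhere},\qquad \mathcal K\ge0\ \text{ on }\{r\ge2R\}. \tag{11}$$

Let $T(\psi)$ be the corresponding operator from §3. On $\{r\ge2R\}$ it equals $T_0=\frac12(n-\lambda\Gamma_E\beta)$. Put $T(\psi)=T_0$ also when $X=0$.

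**Proposition 5.** *There is a solution $\psi=\psi_0+\xi$ of $D\psi=T(\psi)\psi$ with*
$$\xi\in L^2(\hat M)\cap H^1_{\rm loc}(\hat M)\cap H^1(\mathcal E),\qquad \|\xi\|_{L^2}\le C_R.$$
*It satisfies $\operatorname{div}X\ge N$, and $\psi=0$ almost everywhere on $\{X=0\}$.*

*Proof.* Let $S$ be a bounded measurable field of endomorphisms whose symmetric part is at least $\frac12$. Since $D$ is skew-adjoint, $D-S$ and its adjoint are bounded below by $\frac12$. Thus $D-S$ is invertible on $L^2$, with inverse of norm at most $2$.

The operators
$$T_j(\psi)=T_0+\min(1,jx)\,\big(T(\psi)-T_0\big)$$
are uniformly bounded, are continuous in $\psi$, and have symmetric part at least $\frac12$. Given $\eta\in L^2$, solve
$$\big(D-T_j(\psi_0+\eta)\big)(\psi_0+\xi)=0,\qquad \xi\in L^2.$$
We have $(D-T_0)\psi_0\in L^2$, and $T_j=T_0$ on $\{r\ge2R\}$, and $\psi_0$ is supported in $\mathcal E$. So the solution exists and $\|\xi\|_{L^2}\le C_R$, independently of $\eta$ and $j$.

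Give the closed $L^2$ ball of radius $C_R$ the $L^2_{\rm loc}$ topology. The map $\eta\mapsto\xi$ has relatively compact image, by local elliptic estimates and Rellich's theorem. It is continuous, by dominated convergence and uniqueness of $\xi$. The Schauder–Tychonoff theorem gives a solution of $D\psi_j=T_j(\psi_j)\psi_j$.

A subsequence converges to some $\psi$ weakly in $H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$ and almost everywhere. The inequality
$$\operatorname{div}X(\psi_j)=2\langle\psi_j,D\psi_j\rangle\ge|\psi_j|^2$$
passes to the limit. Since $X\in W^{1,1}_{\rm loc}$, its derivative vanishes almost everywhere on $\{X=0\}$. Hence $\psi=0$ almost everywhere on that set.

It follows that $T_j(\psi_j)\psi_j\to T(\psi)\psi$ almost everywhere and in $L^2_{\rm loc}$. So $\psi$ solves the equation.

Finally, $\xi$ and $D\xi$ lie in $L^2$, and $\mathrm{Sc}$ is bounded on $\mathcal E$. The Lichnerowicz formula with cutoffs gives $\xi\in H^1(\mathcal E)$. ∎

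## 6. Proof of Theorem C

Let $\psi$ be the solution from Proposition 5, and let $p=\nabla\psi-\alpha$, with $\alpha=0$ where $\psi=0$. Since the coefficients are bounded,
$$|\nabla\psi|\le|\mathring p|+C|\psi|. \tag{12}$$
Using $\|\xi\|_{L^2}\le C_R$, choose $\epsilon=\epsilon(R)$ so small that
$$\epsilon\int_{\hat M\setminus\{r>2R\}}N\to0\qquad(R\to\infty). \tag{13}$$

### Step 1: the integral inequality

Put $W=(F^\epsilon-x)\nu-s\Theta^\epsilon E$. Both $W$ and $\chi^\epsilon$ are Lipschitz functions of $(X,V)$, smooth where $X\ne0$. They satisfy $|W|+|\chi^\epsilon-t_L|\le CN$. The chain rule gives
$$\begin{aligned}&\operatorname{div}(X-\lambda VE+\zeta W)+\langle Y,\nabla(\zeta\chi^\epsilon)\rangle\\&\qquad=2\langle\ell,\nabla\psi\rangle-(\lambda V+\zeta s\Theta^\epsilon)\operatorname{div}E+\langle\nabla\zeta,W+\chi^\epsilon Y\rangle .\end{aligned}$$
This also holds almost everywhere on $\{X=0\}$, where $\psi$ and $\nabla\psi$ vanish.

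By (4), $|\lambda V+\zeta s\Theta^\epsilon|\le\lambda|V|+sx\le N$. So (1) and Lemma 3 yield
$$\mathcal L(\psi)+\operatorname{div}(\zeta W)+\langle Y,\nabla(\zeta\chi^\epsilon)\rangle\ \ge\ \frac2{n-1}|\mathring p|^2+\frac12\mathcal KN+\langle\nabla\zeta,W+\chi^\epsilon Y\rangle. \tag{14}$$

By completeness there are cutoffs $\vartheta_j\uparrow1$ with $|\nabla\vartheta_j|\le1/j$, equal to $1$ on $\mathcal E$ and supported in the union of $\mathcal E$ and a compact set. Multiply (14) by $\vartheta_j^2$ and integrate. For the three terms on the left, use respectively:

- Lemma 1, applied to $\vartheta_j\psi$;
- the divergence theorem, applied to $\vartheta_j^2\zeta W$;
- Lemma 2, applied to $\vartheta_j^2(\zeta\chi^\epsilon-t_L)+t_L$.

By (12), the terms containing $\nabla\vartheta_j$ are bounded in total by
$$\frac Cj\Big(\int\vartheta_j^2|\mathring p|^2+\|\xi\|_{L^2}^2\Big).$$
Absorb the first summand and let $j\to\infty$. With (11) and (13) we obtain, as $R\to\infty$,
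$$\int\Big(\frac2{n-1}|\mathring p|^2+\frac12\mathcal K_+N\Big)\le\omega(m-\lambda kQ)-t_LA+I_R+o(1), \tag{15}$$
where
$$I_R=\int_{\{R\le r\le2R\}}|\nabla\zeta|\,\big\langle\mathbf n,\ (F-x)\nu-s\Theta E+\chi Y\big\rangle .$$
We have used (13) once more to remove the smoothing from $I_R$.

### Step 2: a uniform estimate on the end

We use a truncated form of the Poincaré inequality in [WX, Lemma 4.2]. Fix a large $r_1$, independent of $R$. On $\{r\ge r_1\}$ put
$$u=\min\big(|\xi|,\ r^{1/2}/10\big),\qquad \mathcal G=\{|\xi|<r^{1/2}/10\}.$$
On $\mathcal G$ we have $x\ge r/2$ and
$$|X-X(\psi_0)|+|V-k|\le Cr^{1/2}u. \tag{16}$$

By (c), $(G,a,b)=(1,\nu,0)+O(r^{1-n})$ on $\mathcal G$. Hence there $\tau\ge1$, $p=\mathring p$, and $\alpha_i=\frac12\Gamma_i\psi+O(r^{3/2-n})$. Consequently
$$|\nabla^0\xi|\le|\mathring p|+C\big(r^{3/2-n}+r^{1/2-\sigma}\big)\qquad\text{on }\mathcal G .$$

Almost everywhere, $\mathbf n(u)\ge-\frac12u-1_{\mathcal G}|\nabla^0\xi|$. Since $\operatorname{div}\mathbf n\to n-1\ge2$, for $r_1$ large we get
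$$\operatorname{div}(u^2\mathbf n)\ge\tfrac12u^2-2u\,1_{\mathcal G}|\nabla^0\xi| .$$
Integrate over $\{r\ge r_1\}$. The inner boundary term is nonpositive. The outer one tends to zero along a sequence of radii, because $u\in L^2$. Therefore
$$\|u\|_{L^2}\le4\|\nabla^0\xi\|_{L^2(\mathcal G)}\le C\big(1+\|\mathring p\|_{L^2}\big). \tag{17}$$

### Step 3: the flux term

The annulus $\{R\le r\le2R\}$ has volume comparable to $R^{n-1}$. On its intersection with $\mathcal G$, the integrand of $I_R$ is $O(R^{1-n})$. The rest of the annulus has volume at most $100\|u\|_{L^2}^2/R$, and the integrand is bounded there. Thus
$$|I_R|\le C+C\|u\|_{L^2}^2/R .$$
With (15) and (17), this shows that $\|\mathring p\|_{L^2}$ and $\|u\|_{L^2}$ stay bounded as $R\to\infty$.

The part of $I_R$ outside $\mathcal G$ therefore tends to zero. The mean of $ru^2$ over the annulus is $O(R^{2-n})$. By (16), outside a subset of relative volume $o(1)$ we have, uniformly,
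$$x/r\to1,\qquad V\to k,\qquad \nu-\mathbf n\to0.$$
On $\mathcal G$ we have $F=U$ and $\chi=0$. The coarea formula gives
$$\int|\nabla\zeta|\,r^{1-n}\to\omega,\qquad \int|\nabla\zeta|\langle\mathbf n,E\rangle\to\omega Q.$$
Properties (c) and (d) now imply
$$\limsup_{R\to\infty} I_R\le\omega\big(\Pi-s\Theta(\infty)Q\big).$$

Since $\lambda k+s\Theta(\infty)=\Phi$, inequality (15) becomes
$$\limsup_{R\to\infty}\int\Big(\frac2{n-1}|\mathring p|^2+\frac12\mathcal K_+N\Big)\le\omega(m-\Phi Q+\Pi)-t_LA. \tag{18}$$
The left side is nonnegative. Letting $L\to\infty$ proves Theorem C. ∎

## 7. Equality in Theorem A

The extremal exterior is admissible and attains equality. Conversely, suppose equality holds. We may assume $Q>0$. Take $t=0$, $c=r_Q$ and $\Phi=Qc^{2-n}$.

We are in the second case of Proposition 4, with $U(0)=0$. So $F=U$ for large $L$, and $\chi=0$. No smoothing is needed, and $\mathcal K\ge0$. By (18), the solutions $\psi_R$ satisfy
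$$\int\big(|\mathring p_R|^2+\mathcal K_RN_R\big)\to0,\qquad \|u_R\|_{L^2}\le C. \tag{19}$$

**A limiting spinor.** On a connected domain, a nonzero $H^1_{\rm loc}$ spinor with $|\nabla\psi|\le C|\psi|$ is locally Lipschitz and nowhere zero. Indeed, $\log(|\psi|+\delta)$ has gradient at most $C$ for every $\delta>0$.

Let $\Omega\subset\hat M$ be a compact connected smooth domain, large enough that
$$\int_{\Omega\cap\{r\ge r_1\}}\frac r{100}>\sup_R\|u_R\|_{L^2}^2.$$
Suppose $\|\psi_R\|_{L^2(\Omega)}\to\infty$ along a subsequence. By (12) and (19), the normalized spinors subconverge almost everywhere to a nowhere vanishing spinor. Then $u_R\to r^{1/2}/10$ almost everywhere on $\Omega\cap\{r\ge r_1\}$, a contradiction.

So $\psi_R$ subconverges weakly in $H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$ and almost everywhere. The limit $\psi=\psi_0+\xi$ satisfies
$$|\nabla\psi|\le C|\psi|,\qquad \operatorname{div}X\ge N,\qquad u\in L^2.$$
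The last property shows $\psi\not\equiv0$. Hence $N>0$ everywhere, and $X\ne0$ almost everywhere. The coefficients therefore converge almost everywhere.

By (9) and (19), $sE=e_*\nu$ and $\nabla\psi=\alpha$. Write $\rho=\rho(x)$ and $w=dx/d\rho$ as in §4, and put $\gamma=kc^{n-2}\rho^{1-n}$. On $\{x>0\}$ these equations read $E=Q\rho^{1-n}\nu$ and
$$\nabla_\nu\psi=\tfrac12\big(w\Gamma_\nu+(n-2)\gamma\beta\big)\psi,\qquad \nabla_v\psi=\tfrac12\Gamma_v\Big(\frac x\rho-\gamma\Gamma_\nu\beta\Big)\psi\quad(v\perp\nu). \tag{20}$$
In particular $\psi$ is smooth on $M\cap\{x>0\}$, up to the boundary.

The function $u/r^{1/2}$ is uniformly Lipschitz and square integrable on the end. Unit balls there have volume bounded below, so it tends to zero. Thus $\xi=o(r^{1/2})$ and $\xi\in L^2(\mathcal E)$. It follows that $\rho/r\to1$ and $\nu-\mathbf n\to0$.

**The metric.** Work on the component of $M\cap\{x>0\}$ that contains the far end. From (20),
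$$\nabla\rho=N\nu,\qquad \nabla V=(n-2)\gamma N\nu,\qquad \nabla N=\big(wx+(n-2)\gamma V\big)\nu .$$
Hence $V+k(c/\rho)^{n-2}$ and $N^2-x^2-V^2$ are constant.

To find the constants, note that $\int_{\mathcal E}r^{-1}=\infty$. So $r|\xi|^2\to0$ along some sequence of points tending to infinity, and $V\to k$ along it.

By (4), the symmetric involution $J=(\Gamma_{X(\psi_0)}+k\beta)/N_0$ fixes $\psi_0$. Therefore
$$\sqrt{x^2+V^2}\ge\langle\psi,J\psi\rangle\ge N-2|\xi|^2.$$
This gives $0\le N^2-x^2-V^2\le4N|\xi|^2$, which tends to zero along the same sequence. We conclude that
$$V=k\big(1-(c/\rho)^{n-2}\big),\qquad N^2=x^2+V^2=f(\rho),$$
where $f$ is the extremal RN–AdS function.

By (4) again, $\psi$ is an eigenvector of $x\Gamma_\nu+V\beta$ with eigenvalue $N>0$. For orthonormal $v,v'\perp\nu$, the operator $\Gamma_{v'}\Gamma_v\Gamma_\nu\beta$ anticommutes with $x\Gamma_\nu+V\beta$. So $\langle\psi,\Gamma_{v'}\Gamma_v\Gamma_\nu\beta\psi\rangle=0$. Differentiating $X$ using (20) now gives
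$$\nabla_\nu\nu=0,\qquad \nabla_v\nu=\frac{\sqrt{f(\rho)}}\rho\,v\quad(v\perp\nu).$$

The flow of $\nu/N$ thus puts the metric in the form $d\rho^2/f+\rho^2h'$, with $h'$ independent of $\rho$. Far out, the level sets of $\rho$ are graphs over $\Sigma$. The projections from these level sets, with metric $h'$, to $(\Sigma,h)$ have bi-Lipschitz constants tending to $1$. Hence $h'$ is isometric to $h$.

Flow one of these level sets inward. By completeness, the flow continues for all $\rho>c$ unless it meets $\partial M$. A first contact is impossible by the maximum principle, because the level sets have positive mean curvature and $\partial M$ has $H\le0$.

So $M$ contains the whole extremal exterior as an open subset. That exterior is complete, because $f$ has a double zero at $c$, and so it is also closed. It is therefore all of $M$, and $E=Q\rho^{1-n}\nu$. ∎
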